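# The Gromov–Sormani compactness conjecture holds in the conformal class of S³ and fails in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider conformally round metrics on $S^3$ with nonnegative scalar curvature, bounded volume and diameter, and no small closed minimal surfaces. We prove that they subconverge in the volume preserving intrinsic flat sense to a geodesic space. This removes the uniform integrability hypothesis of Allen, Tian and Wang in favour of the hypotheses of the Gromov–Sormani conjecture. Under their hypothesis we obtain Gromov–Hausdorff and intrinsic flat convergence in every dimension. An explicit example shows that the conjecture is false without the conformal assumption.

## 1. Introduction

Let MinA denote the infimum of the areas of closed embedded minimal surfaces. Gromov and Sormani ([Gr], [So, Conjecture 4.1]) conjectured that a sequence of closed oriented 3-manifolds with
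$$\mathrm{Sc}\ge0,\qquad \mathrm{Vol}\le V_0,\qquad \mathrm{diam}\le D,\qquad \mathrm{MinA}\ge a>0\tag{1.1}$$
subconverges in the volume preserving intrinsic flat (VF) sense. This means intrinsic flat convergence [SW] together with convergence of the volumes to the mass of the limit. The limit should be a rectifiable geodesic space with Euclidean tangent cones and generalized nonnegative scalar curvature.

**Previous results.** Park, Tian and Wang [PTW] proved the rotationally symmetric case. Warped products on $S^2\times S^1$ are studied in [TW, WW]. The conjecture is recorded as open in November 2026 in [Ru].

For metrics $g_j=u_j^{4/(n-2)}g_0$ conformal to the round sphere $(S^n,g_0)$, Allen, Tian and Wang [ATW] replace (1.1) by
$$\mathrm{Sc}\ge0,\quad V_0^{-1}\le\mathrm{Vol}\le V_0,\quad \mathrm{Vol}_{g_j}(U)\le\Lambda\,\mathrm{Vol}_{g_0}(U)^\alpha\ \text{ for all measurable }U,\tag{1.2}$$
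where $0<\alpha<1$. This excludes concentration of volume by assumption. They prove that $u_j$ subconverges in $L^p$ for $p<\frac{2n}{n-2}$ to a positive lower semicontinuous function, that the volumes converge, and that $\log u_j$ converges uniformly off small sets. They do not obtain convergence of metric spaces. Other metric convergence theorems assume integral curvature bounds [DLX] or a smooth limit [APS].

**New results.** For a lower semicontinuous $u:S^n\to(0,\infty]$, put $d_u(x,y)=\inf_\gamma\int_\gamma u^{2/(n-2)}ds_0$, the infimum being over Lipschitz curves from $x$ to $y$. We say that $g_j$ *converges geometrically* if there is such a $u$ with the following properties.

- **(G1)** $u_j\to u$ in $L^{2n/(n-2)}$, and $-\Delta u+\frac{n(n-2)}4u\ge0$ as distributions.
- **(G2)** $(S^n,d_u)$ is a complete separable geodesic space, and $d_{g_j}\to d_u$ in $L^1(S^n\times S^n)$.
- **(G3)** Integration over $S^n$ defines an integral cycle $\mathbf T$ in $(S^n,d_u)$. Its mass measure is $u^{2n/(n-2)}dV_0$, and its approximate tangent spaces are Euclidean almost everywhere. The manifolds $(S^n,g_j)$ converge in the VF sense to $M_\infty=(\operatorname{set}\mathbf T,d_u,\mathbf T)$.

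Here $\operatorname{set}\mathbf T$ is the set of points of positive lower density.

**Theorem A.** *Let $g_j$ be smooth metrics on $S^3$, conformal to $g_0$ and satisfying (1.1). After pulling back by Möbius transformations, a subsequence converges geometrically. The limit $M_\infty$ is nonzero and geodesic.*

**Theorem B.** *Let $n\ge3$ and let $g_j=u_j^{4/(n-2)}g_0$ be smooth metrics satisfying (1.2). Then a subsequence converges geometrically, and $d_{g_j}\to d_u$ uniformly. In particular it converges in the Gromov–Hausdorff sense.*

**Theorem C.** *There is a sequence of smooth metrics on $S^3$ that satisfies (1.1) and has no VF convergent subsequence.*

Theorem A is the conformal case of the conjecture, with scalar curvature understood distributionally and tangent spaces understood as in [AK2]. We make no claim about other notions of generalized scalar curvature, or about Gromov–Hausdorff tangent cones.

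The main difficulty is the convergence in $L^6$. We try to prescribe as much mean curvature as possible without creating a small local minimizer. The cubes on which a definite amount can be added have summable areas. The other cubes are swept out by almost stable surfaces, and we show that volume can then accumulate only along a single unbranched neck. The diameter bound controls the necks.

Constants $C,c>0$ are absolute unless stated otherwise.

## 2. Superharmonic functions

In §§2–6 we take $n=3$ and use stereographic coordinates, so that $g=u^4\delta$ with $u$ positive and superharmonic on $\mathbb R^3$. Every such function has the form $u=b_0+\int|\cdot-y|^{-1}d\mu(y)$ with $b_0\ge0$ and $\mu\geq 0$. Its mean over $\partial B(x,r)$ is
$$\bar u(x,r)=b_0+\int\max(r,|x-y|)^{-1}d\mu(y),\qquad\text{and we put}\qquad\rho(x,r)=r\,\bar u(x,r)^2 .$$
We use the following standard facts.

- The mean $\bar u(x,r)$ is nonincreasing in $r$. It changes by a bounded factor when $r$ does, or when $x$ moves by $O(r)$.
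- We have $u\ge\bar u(x,r)/2$ on $\overline B(x,r)$, and $\mu(B(x,r))\le r\bar u(x,r)$.
- A sequence with $\bar u_j(0,1)=1$ subconverges in $L^1_{loc}$ to a positive superharmonic function. Then $\bar u_j\to\bar u$ locally uniformly and $\mu_j\rightharpoonup\mu$.
- The function $\varphi=\log u$ satisfies $-\Delta\varphi\ge|\nabla\varphi|^2$. Hence $\int_{B(x,r)}|\nabla\varphi|^2\le Cr$.

Apply the lower bound for $u$ to a ball, and to curves from $x$ to $\infty$. This gives
$$\rho(x,r)\le C\|u\|_{L^6(B(x,r))}^2,\qquad\sum_{i\in\mathbb Z}\rho(x,2^ir)\le C\operatorname{diam}(g).\tag{2.1}$$

For $1<t<2$, the $L^{16}(\partial B(0,t))$ norm of $|\cdot-y|^{-1}$ is at most $C\big||y|-t\big|^{-7/8}$ if $|y|\le4$, and at most $C/|y|$ otherwise. By the Minkowski and Chebyshev inequalities, the radii $t\in(r,2r)$ with
$$t^{-2}\int_{\partial B(x,t)}u^{16}\le C\bar u(x,r)^{16}$$
form a set of measure at least $r/2$. We call these radii, and the corresponding balls, *good*.

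Write $P(F)=\int_{\partial^*F}u^4$ for the $g$-perimeter and $|F|$ for Lebesgue measure. A good ball has $P\le C\rho(x,r)^2$.

**Lemma 2.1.** *Let $u$ be smooth. Suppose that for a.e. $t\in(r,2r)$, deleting $B(x,t)$ from $F$ does not decrease $P$. Then $P(F;B(x,r))\le C\rho(x,r)^2$. Moreover, either $|F\cap B(x,r)|=0$ or $|F\cap B(x,2r)|\ge cr^3$.*

*Proof.* Scale so that $r=\bar u(x,r)=1$. The hypothesis says that $P(F;B(x,t))\le\int_{F\cap\partial B(x,t)}u^4$, and a good radius gives the first claim. Let $v(t)=|F\cap B(x,t)|$. At almost every good radius, the isoperimetric and Hölder inequalities give $v^{2/3}\le C(v')^{3/4}$. If $v(1)>0$, then $(v^{1/9})'\ge c$ at these radii, so $v(2)\ge c$. ∎

For a half-open cube $Q$ with centre $x_Q$ and side $\ell=\ell_Q$, let $2Q$ and $3Q$ be its closed concentric dilates. Put
$$\bar u(Q)=\bar u(x_Q,\ell),\qquad\rho(Q)=\rho(x_Q,\ell),\qquad p_Q=\mu(3Q)/\ell,\qquad\kappa(Q)=\mu(3Q)\,\ell\,\bar u(Q)^3 .$$
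Then $\kappa(Q)\le C\rho(Q)^2$, and $\kappa(Q)$ is upper semicontinuous under convergence of $u$.

Subcubes are always dyadic, and $Q\subset R$ has *depth* $i$ if $\ell_Q=2^{-i}\ell_R$. The formula for $\bar u$ gives
$$\sum_{Q\subset Q'\subset R}p_{Q'}\le C\bar u(Q),\qquad\bar u(Q)\le C\bar u(R)+C\sum_{Q\subsetneq Q'\subset R}p_{Q'}.\tag{2.2}$$
The second inequality also holds with $u(x)$ on the left, for $x\in R$, summing over all subcubes containing $x$. By bounded overlap, any family of subcubes of depth $i$ with $\bar u(Q)\le A\bar u(R)$ satisfies
$$\sum\kappa(Q)\le CA^32^{-i}\kappa(R).\tag{2.3}$$

**Lemma 2.2.**

(a) *The set $R\cap\{u>C\bar u(R)\}$ is covered by subcubes with $\sum\rho(Q)^2\le C\kappa(R)$.*

(b) *Let $K$ be compact. Suppose that, as $r\to0$, we have $\rho(x,r)\to0$ for every $x\in K$, and $\bar u(x,r)=O(r^{-1/5})$ for all but countably many $x\in K$. Then a neighbourhood of $K$ can be covered by finitely many disjoint dyadic cubes of side less than $1$ with $\sum\kappa(Q)$ arbitrarily small.*

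*Proof.* (a) Take the maximal subcubes with $p_Q>2^{-i/4}\bar u(R)$, where $i$ is the depth. By (2.2) they cover the set and satisfy $\bar u(Q)\le C\bar u(R)$. Hence $\rho(Q)^2\le C2^{i/4}\mu(3Q)\ell_Q\bar u(R)^3$. Those of depth $i$ therefore contribute at most $C2^{-3i/4}\kappa(R)$.

(b) Consider the infinite descending sequences of dyadic cubes whose closures meet $K$. Stop a sequence at its first cube with $\ell\le2^{-i_0}$ and $\bar u(Q)\le\ell^{-1/4}$. By (2.3), the stopping cubes have $\sum\kappa=O(2^{-i_0/4})$.

Only countably many sequences are never stopped, and $\kappa\to0$ along each of them. So these can be stopped at cubes of arbitrarily small total $\kappa$. By König's lemma, finitely many of the chosen cubes stop every sequence. Keep the maximal ones. ∎

## 3. Chains of sets

Let $u^4\delta$ extend to a smooth metric on $S^3$ with $\mathrm{MinA}\ge a$, and let $\Omega$ be a Euclidean ball. For integrable $h\ge0$ and $G\subset\Omega$, put
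$$J_h(G)=P(G)-\int_Gh .$$
This functional is lower semicontinuous in $L^1$. It is also submodular: $J_h(F\cap G)+J_h(F\cup G)\le J_h(F)+J_h(G)$.

Call $F$ *$h$-outer* if $J_h(F)\le J_h(G)$ whenever $F\subset G\subset\Omega$. By submodularity, this is equivalent to $J_h(F\cap G)\le J_h(G)$ for all $G\subset\Omega$. The property is preserved by intersections, by $L^1$ limits, and by decreasing $h$. We say *outer* for $0$-outer. Lemma 2.1 applies to the complement of an outer set whenever $B(x,2r)\subset\Omega$.

**Standing assumption in §§3–5.** We are given an outer set $E\Subset\Omega$ with $P(E)<a$. All weights $h,k,\chi$ are nonnegative and vanish outside $E$.

Fix $\eta>0$. An *$h$-chain* is a finite sequence $E=E_0\supset E_1\supset\dots\supset E_m$ of $h$-outer sets with $|E_i\setminus E_{i+1}|<\eta$. Its members are called *$h$-reachable*. An intersection of two reachable sets is reachable: follow the first chain, and then intersect its last member with the members of the second.

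Call $h$ *admissible* if $\emptyset$ is $h$-reachable. In that case every smaller weight is admissible, and $\int_Gh\le P(G)$ for all $G\subset\Omega$.

**Lemma 3.1.**

(a) *There is a smallest $h$-reachable set $T[h]$. It minimizes $J_h$ among the sets $G\subset\Omega$ with $|T[h]\setminus G|<\eta$.*

(b) *The weight $0$ is admissible.*

(c) *If $h$ is admissible, then so is $h'=h+\chi1_{\Omega\setminus T[h+\chi]}$.*

(d) *If $h$ is admissible and $F$ is $h$-reachable, there is a weight $k$ such that $h+k$ is admissible and $F$ minimizes $J_{h+k}$ among all subsets of $\Omega$.*

*Proof.* (a) Take a decreasing sequence of reachable sets whose volumes tend to the infimum. Its intersection $T$ is reachable, and it is the smallest reachable set.

Suppose $|T\setminus G|<\eta$ and $J_h(G)<J_h(T)$. Minimize $J_h$ among the sets containing $G\cap T$, and intersect the minimizer with $T$. The result is still a minimizer, so it is $h$-outer. It is then a reachable proper subset of $T$, a contradiction.

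(b) If $T[0]\neq\emptyset$, its boundary is locally area minimizing by (a). It is therefore a smooth closed embedded minimal surface of area at most $P(E)<a$, which is impossible.

(c) Follow an $(h+\chi)$-chain to $T=T[h+\chi]$. Then continue with the sets $T\cap E_i$, where $(E_i)$ is an $h$-chain ending at $\emptyset$. These sets are $h'$-outer, because $h'=h$ on $T$ and
$$J_{h'}(G)\ge J_h(G\cap T)\ge J_h(G\cap T\cap E_i).$$

(d) We adapt the variational mean curvature of [BGT]. Take an $h$-chain that passes through $F$ and ends at $\emptyset$, and write $J=J_h$. Fix $i$. For $t\ge0$, let $G_t$ minimize $J(G)-t|G|$ among the sets $E_{i+1}\subset G\subset E_i$, with $G_0=E_{i+1}$. These sets increase to $G_\infty:=E_i$. On $E_i\setminus E_{i+1}$ define $k(x)=\inf\{t\in\mathbb Q_+:x\in G_t\}$.

For $t<t'\le\infty$ and any $G\subset\Omega$,
$$J(G\cap G_{t'})-J(G\cap G_t)\ge J\big((G\cap G_{t'})\cup G_t\big)-J(G_t)\ge t\,|G\cap(G_{t'}\setminus G_t)| .$$
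Also $J(G_{t'})-J(G_t)\le t'|G_{t'}\setminus G_t|$ for finite $t'$. Summing over fine partitions and using lower semicontinuity, we get
$$J(G\cap E_i)-J(G\cap E_{i+1})\ge\int_{G\cap(E_i\setminus E_{i+1})}k,$$
with equality if $G\supset E_i$. Now sum over $i$ and use $J(G)\ge J(G\cap E)$. This shows that $J_{h+k}\ge0$, with equality on the chain. ∎

We record one consequence. If $B(x,r)\subset E$, $r\le R$ and $B(x,2R)\subset\Omega$, then
$$\rho(x,r)\le C\rho(x,R).\tag{3.1}$$
Indeed, for small $\eta$ some member $F$ of a $0$-chain fills between one third and two thirds of $B(x,r)$. The relative isoperimetric inequality and Lemma 2.1 give $c\rho(x,r)^2\le P(F;B(x,R))\le C\rho(x,R)^2$.

## 4. Rigid cubes

Let $L\ge100$ be an absolute constant, to be fixed at the end of this section. The constants $C,c$ in this section do not depend on $L$. Put $B_Q=B(x_Q,L\ell_Q)$, and consider only cubes with $10B_Q\subset E$.

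**Definition.** A cube $Q$ is *$\varepsilon$-rigid* if, for some $\eta\le\varepsilon\ell_Q^3$, there is an admissible $h$ that vanishes on $B_Q$ and has the following property. Whenever $k$ vanishes outside $B_Q\cap\{u\le\bar u(Q)/\varepsilon\}$ and $h+k$ is admissible, we have $\int k\le\varepsilon\rho(Q)^2$.

Take $\varepsilon_j$-rigid cubes with $\varepsilon_j\to0$, possibly for different metrics. Rescale so that each is the unit cube centred at $0$ and $\bar u_j(0,1)=1$. We call an $L^1_{loc}$ limit $u$ of the $u_j$ a *rigid limit*. Write $B=B(0,L)$.

**Proposition 4.1.** *There are absolute constants $L,c_0,C_0$ such that every rigid limit has the following properties.*

(i) *For all but countably many $x\in B$, we have $\bar u(x,r)=O(r^{-1/5})$ as $r\to0$.*

(ii) *There is at most one $z\in B(0,20)$ with $\rho(z,r)\not\to0$ as $r\to 0$. If it exists, then $\rho(z,r)\ge c_0$ for all $r\le1$.*

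(iii) *For $x\in B(0,10)$ we have $\sum\rho(x,2^{-i})^2\le C_0$. The sum is over those $i\ge0$ with $2^{-i}\le|x-z|$, or over all $i\ge0$ if there is no $z$.*

### Step 1. Stable approximations

Let $h_j$ be the weights in the definition of rigidity. In an $h_j$-chain ending at $\emptyset$, choose members $E_j(s)$ for $0\le s\le1$, increasing in $s$, with $\big||E_j(s)\cap B|-s|B|\big|\le\varepsilon_j$. By Lemma 2.1, along a subsequence $E_j(s)\cap B$ converges in $L^1$ to a set $T(s)$ for rational $s$, and hence for all $s$.

The dichotomy of Lemma 2.1 for the complements passes to the limit. So we may represent $T(s)$ by its set of density-one points in $B$, which is open. The same dichotomy gives
$$T(0)=\emptyset,\qquad T(1)=B,\qquad T(s)=\bigcup_{s'<s}T(s'),\tag{4.1}$$
and also the following.

**(K)** If $F_j$ is outer for $u_j$ and $F_j\cap B\to T(s)$, then each compact subset of $T(s)$ lies in $F_j$ for large $j$.

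We claim that for each $s$ there are sets $T_j$ with the following properties.

- **(T1)** $T_j$ is outer and $T_j\cap B\to T(s)$.
- **(T2)** In $B$, the boundary $\partial T_j$ is a smooth stable critical point of $P-\int\chi_j$, where $\chi_j$ is smooth and $\chi_j\to0$ in $C^1$.
- **(T3)** $T_j$ minimizes $P-\int k_j$ under changes compactly supported in $B$. Here $k_j\ge0$ and $\int_Gk_j\le P(G)$ for all $G$, and $\int_{B\cap\{u_j\le1/\varepsilon_j\}}k_j\le\varepsilon_j$. In particular $k_ju_j^{-4}\to0$ in $L^1(B)$.

To see this, fix $0\le\chi\in C_c^\infty(T(s))$. By (K), $E_j(s)$ contains the support of $\chi$ for large $j$, so it is $(h_j+\chi)$-reachable. Hence $T_j:=T[h_j+\chi]\subset E_j(s)$. Lemma 3.1(c) and rigidity give $\int_{\{u_j\le1/\varepsilon_j\}\setminus T_j}\chi\le\varepsilon_j$. Therefore $\int_{B\setminus T_j}\chi\to0$.

Now let $\chi\to0$ in $C^1$ slowly with $j$, with $\{\chi>0\}$ exhausting $T(s)$. This gives (T1). Lemma 3.1(a) and the regularity of local minimizers give (T2). Lemma 3.1(d), applied to $h_j$ and $T_j$, together with rigidity gives (T3).

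From now on, $V_j$ is a component of $T_j\cap B$ and $\Sigma_j=\partial V_j\cap B$. Areas, normals and curvatures of $\Sigma_j$ are Euclidean.

### Step 2. No area is lost in the limit

Let $0\le\psi\in C_c^\infty(B)$ and let $G$ have finite perimeter. In (T3), use the competitor that equals $G$ on $\{\psi u_j^{-4}>t\}$ and equals $T_j$ elsewhere. Integrating in $t$ with the coarea formula gives
$$\int_{\partial T_j}\psi\le\int_{\partial^*G}\psi+\int_{G\triangle T_j}\Big(|\nabla\psi|+4\psi|\nabla\varphi_j|+\psi k_ju_j^{-4}\Big).$$
Take for $G$ the $L^1$ limit of $T_j$. Since $\nabla\varphi_j$ is bounded in $L^2$, the last integral tends to $0$. So the perimeter measures of $T_j$ converge to that of $G$.

These measures are the sums of those of $V_j$ and $T_j\setminus V_j$. Lower semicontinuity for each summand then gives
$$V_j\to V\text{ in }L^1_{loc}\quad\Longrightarrow\quad\mathcal H^2|_{\Sigma_j}\rightharpoonup|D1_V|.\tag{4.2}$$

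### Step 3. A curvature bound

Filling a cavity of $V_j$ would decrease $P(T_j)$. So either $\Sigma_j$ is a closed connected surface enclosing $V_j$, or it has no compact component.

We drop the index $j$ in the following computation. Let $\nu$ be the outer normal and $b=\chi u^{-4}$. The Euler–Lagrange equation is $H+4\varphi_\nu=b$. Stability says that
$$\int_\Sigma u^4\Big(|\nabla\xi|^2+\big(4\varphi_{\nu\nu}-|\mathrm{II}|^2-b_\nu\big)\xi^2\Big)\ge0 .$$
Put $\xi=u^{-2}\psi$ and integrate by parts. Use $\varphi_{\nu\nu}=\Delta\varphi-\Delta_\Sigma\varphi-H\varphi_\nu$ and $\Delta\varphi\le-|\nabla\varphi|^2$. We obtain $\int|\nabla\psi|^2+q\psi^2\ge0$, where
$$\begin{aligned}q&=-2\Delta_\Sigma\varphi-|\mathrm{II}|^2-4\varphi_\nu^2-4H\varphi_\nu-b_\nu\\&=-2\Delta_\Sigma\varphi+\tfrac32K_\Sigma-\tfrac14|\mathrm{II}|^2-\tfrac32Hb+\tfrac34b^2-u^{-4}\chi_\nu .\end{aligned}$$
The second line uses the Euler–Lagrange equation and $H^2=|\mathrm{II}|^2+2K_\Sigma$. The last three terms are at most $\frac18|\mathrm{II}|^2+\delta_j$, with constants $\delta_j\to0$.

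A nonnegative Schrödinger operator has a positive supersolution on each component [FS]. Write it as $e^{w}$. Then
$$e_j:=-\Delta_\Sigma(w+2\varphi)+\tfrac32K_\Sigma+\delta_j\ \ge\ |\nabla w|^2+\tfrac18|\mathrm{II}|^2 .\tag{4.3}$$
We claim that for large $j$,
$$\int_{\Sigma_j\cap B(y,r)}e_j\le C\qquad\text{whenever }B(y,2r)\subset B.\tag{4.4}$$

Scale so that $r=\bar u(y,r)=1$. By Lemma 2.1 and $u\ge c$, the area and the $L^2$ norm of $\varphi$ on $\Sigma\cap B(y,2)$ are bounded. Let $\psi$ be a nonincreasing radial cutoff between $B(y,1)$ and $B(y,2)$.

We use a local Gauss–Bonnet argument, as in [Il]. For a.e. $t$, the curves $\Sigma\cap\partial B(y,t)$ have curvature
$$|\vec k|\le\frac{|\mathrm{II}|+1/t}{\big|\nabla^\Sigma|x-y|\big|}.$$
By Fenchel's theorem there are at most $\frac1{2\pi}\int|\vec k|$ of these curves. Since $\Sigma$ has at most one closed component, Gauss–Bonnet gives $\int_{\Sigma\cap B(y,t)}K_\Sigma\le4\pi+2\int|\vec k|$. The coarea formula now yields $\int K_\Sigma\psi^2\le C+C\int\psi|\mathrm{II}|$.

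Multiply the definition of $e_j$ by $\psi^2$. Integrate by parts once in $w$ and twice in $\varphi$. This gives
$$\int e_j\psi^2\le C+C\int\psi\big(|\nabla w|+|\mathrm{II}|\big)+C\int_{\Sigma\cap B(y,2)}|\varphi|\big(1+\psi|H|\big).$$
Young's inequality and (4.3) prove (4.4).

Next let $y\in\Sigma_j$, $B(y,2r)\subset B$ and $r\le\operatorname{diam}V_j$. The component of $\Sigma_j$ through $y$ leaves $B(y,r/3)$. Centre on it $N$ disjoint balls of radius $\sigma=r/(8N)$ inside $B(y,r)$. By (4.4), one of them has $\int H^2\le C/N$.

Simon's monotonicity inequality [Si, (1.3)] says that $\sigma^{-2}\operatorname{area}+\int H^2\ge c$ on such a ball. Taking $N$ large and absolute, we get
$$cr^2\le\operatorname{area}(\Sigma_j\cap B(y,r))\le Cr^2.\tag{4.5}$$
Apply this to disjoint balls of radii $2^{-i}r/10$, centred on $\Sigma_j$ at distances $2^{-i}r/3$ from $y$. We obtain
$$c\sum_{i\ge0}\rho_j(y,2^{-i}r)^2\le P(V_j;B(y,r))\le C\rho_j(y,r)^2.\tag{4.6}$$

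### Step 4. Leaves and their blow-ups

Take sets $T_j$ satisfying (T1)–(T3) along a subsequence. Take components $V_j$ that meet a fixed compact subset of $B$ and have diameters bounded below. After passing to a further subsequence:

- $V_j\to V$ in $L^1$, and $\Sigma_j\to\Sigma$ locally in the Hausdorff sense;
- $e_j\,dA\rightharpoonup m$ and $\Delta_{\Sigma_j}(\varphi_j+w_j/2)\,dA\rightharpoonup\lambda$ as Radon measures on $B$.

We call $(V,\Sigma,m,\lambda)$ a *leaf at level $s$*. By (4.3), $|\lambda|\le Cm$. By (K), $V$ is a union of components of $T(s)$. By (4.2) and (4.5), $\Sigma=\partial V\cap B$.

**Lemma 4.2.** *Let $V^k$ be leaves, and let $x_k\to x\in B$ and $r_k\to0$. Assume that $\operatorname{dist}(x_k,\Sigma^k)=O(r_k)$ and $\operatorname{diam}V^k/r_k\to\infty$. Rescale by $y\mapsto(y-x_k)/r_k$ and divide $u$ by $\bar u(x_k,r_k)$. Assume that the rescaled measures $m^k$ tend to zero locally outside one point.*

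*Then, along a subsequence, $V^k$ converges to a half-space $\Pi$, and $\Sigma^k\to\partial\Pi$ locally in the Hausdorff sense. The rescaled conformal factors converge to a function $\tilde u=e^{\tilde\varphi}$. For $W=\Pi$ and for $W=\mathbb R^3\setminus\Pi$,*
$$\int_W\psi|\nabla\tilde\varphi|^2\le\int_W\nabla\tilde\varphi\cdot\nabla\psi\qquad(0\le\psi\in C_c^\infty(\mathbb R^3)).\tag{4.7}$$

*Proof.* Replace each $V^k$ by one of its smooth approximants, with index $j(k)$ so large that the rescaled limits are unchanged and the rescaled errors $b_j$, $\delta_j$ and $k_ju_j^{-4}$ still tend to zero. Then (4.2)–(4.5) hold for this sequence on all bounded sets, and $\int|\mathrm{II}|^2\to0$ locally outside one point.

We use Simon's graphical decomposition [Si, Lemma 2.1]. It concerns a properly embedded surface in a ball, with bounded area ratio and $\int|\mathrm{II}|^2\le\epsilon^2$ for small $\epsilon$. In the half ball, the surface consists of boundedly many graphs of slope at most $C\epsilon^{1/6}$ over planar domains, apart from pieces of total relative diameter at most $C\epsilon^{1/2}$.

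Hence our limit is locally a finite union of planar discs outside one point. These discs do not cross, because the surfaces are embedded. By (4.5), the limit consists of a finite number $\vartheta\ge1$ of parallel planes, counted with multiplicity.

Blow this limit down and take another diagonal sequence. Its area measures converge to $\vartheta$ times a single plane. By (4.2) this is the perimeter measure of a set, so $\vartheta=1$. Thus the sets converge to a half-space.

Finally, $\varphi_\nu=(b-H)/4$ is locally bounded in $L^2$ on the surfaces, and tends to zero in $L^2$ locally outside one point. So it tends to zero in $L^1_{loc}$. Multiply $-\Delta\varphi\ge|\nabla\varphi|^2$ by $\psi$, integrate over either side of the surface, and pass to the weak $L^2$ limit of $\nabla\varphi$. This gives (4.7). ∎

The lemma applies to any fixed leaf with $x_k\in\Sigma$, because $m(B(x,r)\setminus\{x\})\to0$ as $r\to 0$. We deduce a separation property.

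**(S)** Every point of $\overline V\cap B$ has a neighbourhood that meets exactly one component of $V$.

Let $x\in\Sigma$. By the lemma there is $r_0>0$ with the following property. For $y\in\Sigma\cap B(x,r_0)$ and $r\le r_0$, the set $\Sigma\cap B(y,r)$ lies within $r/100$ of a plane through $y$. Of the two remaining caps of $B(y,r)$, one lies in $V$ and the other misses $V$.

The caps in $V$ for $(y,r)$ and $(y,r')$ meet when $r/2\le r'\le r$. Those for $(y,r_0/2)$ and $(x,r_0)$ meet when $|x-y|<r_0/2$. So all these caps lie in one component of $V$. If $p\in V$ is close to $x$ and $y\in\Sigma$ is nearest to $p$, then $B(p,|p-y|)\subset V$ meets the cap for $(y,2|p-y|)$. This proves (S).

### Step 5. The growth exponent at a point of a leaf

Let $x\in\Sigma$ and put $\beta=-\lambda(\{x\})/2\pi$. We claim that every blow-up $\tilde u$ of $u$ at $x$ satisfies
$$ct^{-\beta}\le\overline{\tilde u}(0,t)\le Ct^{-\beta}\qquad(t>0).\tag{4.8}$$

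Use the smooth sequence from the proof of Lemma 4.2. The functions $\varphi_j$ are locally bounded in $L^2(\Sigma_j)$. So $\varphi_j\,dA$ subconverges to $\Phi\,dA$ on the limit plane, for some $\Phi\in L^2_{loc}$.

Let $\psi$ be a radial test function that is constant near $0$. Then
$$\int\varphi_j\Delta_{\Sigma_j}\psi=\int\psi\,\Delta_{\Sigma_j}(\varphi_j+w_j/2)+\tfrac12\int\nabla w_j\cdot\nabla\psi\longrightarrow\lambda(\{x\})\psi(0).$$
We have $\Delta_{\Sigma_j}\psi=\operatorname{tr}_{T\Sigma_j}D^2\psi-H\psi_\nu$. The tangent planes converge in measure, and $H\to0$ in $L^2$ on the support of $\nabla\psi$. So the left side tends to $\int\Phi\Delta\psi$.

It follows that the circular means of $\Phi$ equal $-\beta\log t$ plus a constant. On the other hand, the mean of $\varphi_j$ over $\Sigma_j\cap\{t<|y|<2t\}$ is within $C$ of $\log\bar u_j(0,t)$. The lower bound here is pointwise, and the upper bound follows from Jensen's inequality and Lemma 2.1. Since $\overline{\tilde u}(0,1)=1$, this proves (4.8).

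By (4.8), $\beta=\beta(x)$ is nonnegative and does not depend on the leaf through $x$. If $\beta(x)=0$, then $\limsup_{r\to0}\bar u(x,tr)/\bar u(x,r)\le C$ for every $t$. Iterating with a small $t$ gives $\bar u(x,r)=O(r^{-1/5})$.

### Step 6. Only countably many points have $\beta>0$

Let $X$ be the set of points that lie on the boundary $\Sigma$ of some leaf and have $\beta>0$. For each $y\in X$ fix such a leaf $(V_y,\Sigma_y,m_y,\lambda_y)$. Let $X_{k,l}$ be the set of $y\in X$ such that:

- $B(y,1/l)$ lies in $B$ and meets exactly one component of $V_y$;
- $\operatorname{diam}V_y\ge1/l$;
- $m_y(B(y,1/l)\setminus\{y\})<1/k$.

For each $k$, these sets increase to $X$ as $l\to\infty$.

Suppose that $X$ is uncountable. A subset of $\mathbb R^3$ has only countably many isolated points, so some $x\in X$ is not an isolated point of any $X_{k,l}$. Choose $l_k\ge k$ with $x\in X_{k,l_k}$. Then choose $y_k\in X_{k,l_k}$ with $0<|x-y_k|<1/(kl_k)$.

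If $x\in\Sigma_{y_k}$, then $\beta(x)\le Cm_{y_k}(\{x\})\le C/k$. So for large $k$,
$$0<r_k:=\operatorname{dist}(x,\Sigma_{y_k})\le|x-y_k|.$$
Apply Lemma 4.2 with centre $x$ and scales $r_k$, both to $V_x$ and to $V_{y_k}$. In $B(x,kr_k/2)$ each of these sets agrees with a component of some $T(s)$. Any two such components are nested or disjoint. Hence the two limit planes are parallel, and they bound a slab $W$ of width $1$.

A partition of unity gives (4.7) on this slab. Testing with $\psi^2$, we get
$$\int_W\psi^2|\nabla\tilde\varphi|^2\le4\int_W|\nabla\psi|^2 .$$
Logarithmic cutoffs make the right side tend to zero. So $\tilde u$ equals a positive constant on $W$. By the minimum principle in the two remaining half-spaces, $\tilde u$ is at least this constant everywhere. This contradicts (4.8) as $t\to\infty$.

### Step 7. Enclosed points

For $x\in B$ let $s(x)=\inf\{s:x\in T(s)\}$. By (4.1), $x\notin T(s(x))$. For $s>s(x)$, let $U_s(x)$ be the component of $T(s)$ containing $x$. Call $x$ *enclosed* if $\operatorname{diam}U_s(x)\to0$ as $s\downarrow s(x)$.

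We use the following construction. Let $s_k\downarrow s$, and let $U_k$ be the components of $T(s_k)$ containing a fixed point. Suppose that the continuum $K=\bigcap\overline{U_k}$ is not a point.

Choose compact connected subsets of $U_k$ that contain the fixed point and are $1/k$-dense in $U_k$. By (K), the $k$-th subset lies in a component of the approximant $T_j$ of $T(s_k)$, for large $j$. A diagonal sequence gives a leaf $V$ at level $s$ with $K\cap B\subset\overline V$. Together with (S), this has three consequences.

**(E1)** *A point of $B$ is not enclosed if and only if it lies on the boundary of a component of some $T(s)$. In that case it lies on the boundary of a leaf.*

If $x$ is not enclosed, apply the construction with $s=s(x)$. Conversely, let $x\in\partial U$ for a component $U$ of $T(s)$. Then $s\le s(x)$, and $U\subset U_{s'}(x)$ for all $s'>s(x)$.

**(E2)** *If $U\Subset B$ is a component of $T(s)$, then the closures of the components of $T(s')$ containing $U$ shrink to $\overline U$ as $s'\downarrow s$.*

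Indeed, by (S), $\overline U$ is open and closed in $K$.

**(E3)** *A component $U\Subset B$ of $T(s)$ contains at most one enclosed point.*

Suppose it contains two, $x$ and $y$. Let $s_*$ be the infimum of the levels at which they lie in a common component. By (4.1) this infimum is not attained. Apply the construction with $s_k\downarrow s_*$. The continuum $K$ lies in $B$, so by (S) it lies in the closure of one component of $T(s_*)$. By (E1), $x$ and $y$ lie in that component, a contradiction.

By (E3), applied at rational levels, there are only countably many enclosed points. Together with (E1) and Steps 5 and 6, this proves (i).

### Step 8. Proof of (ii) and (iii)

By (K), every component $U$ of $T(s)$ is part of a leaf. So (4.6) gives
$$\sum_{i\ge0}\rho(y,2^{-i}r)^2\le C\rho(y,r)^2\quad\text{if }y\in\partial U,\ r\le\operatorname{diam}U,\ B(y,3r)\subset B.\tag{4.9}$$
In particular, $\rho(x,r)\to0$ at every point that is not enclosed.

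Now let $U\Subset B$, and let $V_j$ be the component of $T_j\cap B$ containing a fixed point of $U$. By (S) and connectedness, $V_j$ eventually lies in any given neighbourhood of $\overline U$. Deleting $V_j$ in (T3) gives $P(V_j)\le\int_{V_j}k_j$.

Let $z$ be the enclosed point of $U$, if there is one. Apply Lemma 2.2(b) to $\overline U\setminus B(z,r)$, or to $\overline U$ if there is no $z$. Then apply Lemma 2.2(a) to $u_j$ on each of the finitely many resulting cubes.

We have $\int_Qk_j\le C\rho_j(Q)^2$ for each cube $Q$ involved, and the integral of $k_j$ over any set where $u_j$ stays bounded tends to zero. Therefore
$$\limsup P(V_j)\le C\rho(z,r)^2,$$
where the right side is $0$ if there is no $z$. Comparing with (4.6), we see that $U$ does contain an enclosed point $z$. We also get
$$\rho(z,R)\le C\rho(z,r)\qquad\text{for }r\le R=\operatorname{diam}U,\text{ provided }B(z,4R)\subset B.\tag{4.10}$$

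Let $z\in B(0,20)$ be enclosed. By (4.1) and (E2), $\operatorname{diam}U_s(z)$ is continuous in $s$ until it reaches $R=L/10$. Take $U=U_s(z)$ with this diameter. By (3.1) and (4.10), the numbers $\rho(z,r)$ for $r\le R$ are all comparable. Since $\rho(z,1)\ge c$, they are at least an absolute constant $c_0$.

If $y\in\partial U$, then $\rho(y,r)$ is comparable to $\rho(z,r)$ for $r\ge|y-z|$. So (4.9) gives $\log(R/|y-z|)\le C$, that is, $U\supset B(z,cL)$. We now fix $L$ with $cL>40$. By (E3), $z$ is the only enclosed point in $B(0,20)$. This proves (ii).

For (iii), let $x\in B(0,10)$ with $x\ne z$. By (E1), $x\in\partial U$ for some component $U$. If $\operatorname{diam}U\ge1$, use (4.9) with $r=1$. Otherwise $U\Subset B$ contains an enclosed point, which must be $z$. Then $|x-z|\le\operatorname{diam}U$, and (4.9) and (3.1) give the bound. ∎

## 5. Summing over cubes

Assume also that $\operatorname{diam}(g)\le D$. Fix a cube $Q_0$ with $20B_{Q_0}\subset E$. All cubes in this section are subcubes of $Q_0$. By (3.1), there is $C_1\ge1$ with $\rho(Q')\le C_1\rho(Q)$ whenever $Q'\subset Q$.

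Given constants $N,\theta,\varepsilon,M$, call $Q$:

- a *neck*, with *witness* $x$, if $x\in2Q$ and $\rho(x,2^{-N}\ell_Q)\ge\frac12c_0\rho(Q)$;
- *heavy* if $p_Q\ge\theta\bar u(Q)$, or equivalently $\kappa(Q)\ge\theta\rho(Q)^2$;
- *exceptional* if it is heavy and not $\varepsilon$-rigid;
- *decaying* if it has a partition into subcubes of depths between $1$ and $M$ with $\sum\kappa(Q')\le\kappa(Q)/(2C_1)$.

**Lemma 5.1.** *There are absolute constants $N,\theta,\varepsilon,M$ with the following properties. Necks and their parents are heavy, and cubes that are not heavy are decaying. Every non-exceptional $Q$ satisfies:*

(a) *$Q$ is decaying or is a neck.*

(b) *If a child of $Q$ is a neck, then $Q$ is a neck. In that case, any two points of $B(x_Q,9\ell_Q)$ that witness necks of side $\ell_Q/2$ are within $\ell_Q/20$ of each other.*

*Proof.* Normalize so that $\ell_Q=\bar u(Q)=1$ and $x_Q=0$. A witness $x$ as in (b) has $\rho(x,2^{-N-1})\ge c$. By (3.1), $\rho(x,2^{-i})\ge c$ for $0\le i\le N+1$, with $c$ independent of $N$. By Proposition 4.1(iii), we can choose $N$ so large that, in a rigid limit, these inequalities force $z$ to exist and $|x-z|<1/100$.

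Enlarge $N$ so that a witness $x$ of any neck $Q$ satisfies $\bar u(x,2^{-N}\ell_Q)\ge2\bar u(x,\ell_Q/2)$. The difference of these two means is at most $2^Np_Q$. So necks and their parents are heavy if $\theta$ is small.

If $Q$ is not heavy and $2^i\theta\le1$, then (2.2) and (2.3) show that its subcubes of depth $i$ have $\sum\kappa\le C2^{-i}\kappa(Q)$. Fix $i$ large and then $\theta$ small. Then such a $Q$ is decaying for all $M\ge i$.

It remains to treat heavy rigid cubes. Suppose that (a) or (b) fails for such a cube $Q_j$ with $\varepsilon=1/j$ and $M=j$, for all large $j$. Pass to a rigid limit, with unit cube $Q$.

If $z\in2Q$, then Proposition 4.1(ii) shows that $Q_j$ is a neck for large $j$. Otherwise Lemma 2.2(b) applies to $\overline Q$. Since $\kappa_j(Q)\ge\theta$, it shows that $Q_j$ is decaying for large $j$. So (a) holds for large $j$.

In (b), every limit of witnesses is within $1/100$ of $z$. If one of these witnesses belongs to a child of $Q$, then $z\in2Q$. So (b) also holds for large $j$, a contradiction. ∎

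**Lemma 5.2.** *For every $R\subset Q_0$,*
$$\sum_{Q\subset R\ \text{exceptional}}\rho(Q)^2\le C\kappa(R).$$

*Proof.* We first prove the bound with $C\rho(R)^2$ on the right. Take a finite family of exceptional subcubes, and fix $\eta\le\varepsilon\min\ell_Q^3$. Define
$$A(t)=\sup\Big\{\int h:\ h\text{ is admissible and vanishes outside }2B_R\cap\{u\le t\}\Big\}.$$
This is well defined by Lemma 3.1(b), and it is nondecreasing. Enclosing $2B_R$ in a good ball gives $A\le C\rho(R)^2$.

Let $\mathcal E_i$ consist of the cubes of the family with $2^i\le\bar u(Q)<2^{i+1}$. On their balls $B_Q$ we have $u>c2^i$. Select cubes of $\mathcal E_i$ with disjoint balls $B_Q$ greedily, in order of decreasing size.

Start from any competitor $h$ for $A(c2^i)$. It vanishes on all the selected balls. Since the selected cubes are not rigid, we can add weights on these balls one after another and remain admissible. Hence
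$$\varepsilon\sum_{\text{selected}}\rho(Q)^2\le A(2^{i+1}/\varepsilon)-A(c2^i).$$
Every $Q'\in\mathcal E_i$ lies in $3B_Q$ for some selected $Q$ with $\ell_Q\ge\ell_{Q'}$. For fixed $Q$ these cubes are heavy, so
$$\sum\rho(Q')^2\le C\sum\kappa(Q')\le C2^{3i}\ell_Q\,\mu(4B_Q)\le C\rho(Q)^2 .$$
The intervals $[c2^i,2^{i+1}/\varepsilon]$ have bounded overlap. Summing over $i$ gives the bound $C\rho(R)^2$, which proves the lemma when $R$ is heavy.

For general $R$, repeatedly replace the cubes that are not heavy by their decaying partitions, and stop at heavy cubes. The cubes produced have $\sum\kappa\le2\kappa(R)$. Each exceptional cube lies either inside a stopped cube or within $M$ levels below a produced cube. The lemma follows. ∎

**Proposition 5.3.** *For every $R\subset Q_0$,*
$$\int_R\big(u-C\bar u(R)\big)_+^6\le CD\,\kappa(R).\tag{5.1}$$
*Moreover, suppose that the functions $u_j$ satisfy the assumptions of this section with the same $Q_0$ and $D$, and converge in $L^1_{loc}$ to a positive superharmonic $u\in L^6$. Then a subsequence converges in $L^6(Q_0)$.*

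*Proof.* **Necks.** For a neck $Q\subsetneq R$, let $Q^*$ be its smallest strict ancestor that is exceptional or equal to $R$. By Lemma 5.1(b), all cubes strictly between $Q$ and $Q^*$ are non-exceptional necks. Also $Q^*$ is heavy. Group the necks according to the child of $Q^*$ that contains them.

Within a group, any two cubes of the same side $\ell$ have centres within $4\ell$ of each other. This follows by induction on the depth. If it holds for the parents, then Lemma 5.1(b) puts the witnesses of the children within $\ell/10$ of each other, and $2\sqrt3+1/10<4$.

Thus a group contains at most $C$ cubes of each depth, and they lie close to the ancestors of any deeper member. By (2.1), $\sum\rho(Q)\le CD$ over the group. Also $\rho(Q)\le C_1\rho(Q^*)$.

Call a cube *bad* if it is a neck, is exceptional, or equals $R$. Lemma 5.2 now gives
$$\sum_{\text{bad}}\kappa(Q)\rho(Q)\le CD\,\kappa(R).\tag{5.2}$$

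**All cubes.** For $q=0,1$, let $S_q(l)$ be the sum of $\kappa\rho^q$ over all subcubes of $R$ of depth $l$. Let $Z_q(l)$ be the same sum over the bad cubes.

Starting from $R$, replace each bad cube by its children, and each other cube by its decaying partition. A step of the first kind multiplies $\sum\kappa\rho^q$ by at most $C$. A step of the second kind multiplies it by at most $1/2$ and descends at most $M$ levels. Every cube is within $M$ levels below a cube produced in this way. Therefore
$$S_q(l)\le C\sum_{i\le l}2^{-(l-i)/M}Z_q(i).\tag{5.3}$$

For nonnegative numbers, $(\sum_ip_i)^6\le6\sum_ip_i(\sum_{l\le i}p_l)^5$. By (2.2), the left side of (5.1) is therefore at most
$$C\sum_{Q\subset R}p_Q\,\bar u(Q)^5\ell_Q^3=C\sum_{Q\subset R}\kappa(Q)\rho(Q).$$
So (5.1) follows from (5.2) and (5.3).

**The sequence.** Take $R=Q_0$. Pass to a subsequence along which each cube is eventually always exceptional or eventually never exceptional. Let $\mathcal E$ consist of $Q_0$ and the cubes of the first kind.

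For the limit $u$, Lemma 5.2 and Fatou's lemma give $\sum_{\mathcal E}\rho(Q)^2<\infty$. Let $\omega_l$ be the maximum of $\rho(Q)$ at depth $l$. Since $u\in L^6$, (2.1) gives $\omega_l\to0$. The description of the groups now yields
$$\limsup_jZ_0^{(j)}(l)\le C\sum_{Q\in\mathcal E}\min(\rho(Q),\omega_l)^2\longrightarrow0\qquad(l\to\infty).$$
By (5.3), $\limsup_jS_0^{(j)}(l)\to0$ as well. Summing (5.1) over the cubes of depth $l$ shows that the functions $u_j^6$ are uniformly integrable on $Q_0$. Vitali's theorem finishes the proof. ∎

## 6. Convergence in $L^6$

**Lemma 6.1.** *A smooth metric $g=u^4\delta$ on $S^3$ with $\mathrm{Sc}\ge0$ satisfies $\mathrm{MinA}\le C\operatorname{diam}(g)\sup_{x,r}\rho(x,r)$.*

*Proof.* Fix $\eta>0$. Consider finite sequences of sets whose successive symmetric differences have $g$-volume less than $\eta$. Define the *cost* of $F$ as the infimum, over such sequences from $\emptyset$ to $F$, of the largest perimeter.

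A good ball centred at $x$ with radius in $(r,2r)$ is covered by at most $C$ good balls centred in it with radii in $(r/2,r)$. Add the small balls to the large one, one at a time, along their own sequences. Their union contains the large ball, so we may then remove them one at a time and arrive at $\emptyset$. Thus the cost of the large ball is at most $C\rho(x,r)^2$ plus the largest cost of a small ball.

Start with a ball whose complement has volume less than $\eta$, and iterate until the balls have volume less than $\eta$. By (2.1), the cost of $S^3$ is at most
$$C\sup_x\sum_i\rho(x,2^i)^2\le W:=C\operatorname{diam}(g)\sup\rho .$$

Let $c_\epsilon$ be the mountain-pass level of $\int\frac\epsilon2|\nabla f|^2+\frac{(1-f^2)^2}{4\epsilon}$ for paths in $H^1(S^3,g)$ from $-1$ to $1$. Guaraco [Gu, Theorem B] shows that there is a closed embedded minimal surface of area at most $C\liminf c_\epsilon$.

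Put $f_0=2\cdot1_F-1$ and $f=e^{\epsilon^2\Delta_g}f_0$. For $\epsilon$ small depending only on $g$, the standard heat semigroup estimates give
$$|\nabla f|\le C/\epsilon,\qquad\|\nabla f\|_1\le CP(F),\qquad\|f-f_0\|_1\le C\epsilon P(F).$$
So $f$ has energy at most $CP(F)$. Interpolate linearly between these functions along a sequence of sets from $\emptyset$ to $S^3$. Letting $\eta\to0$ with $\epsilon$ fixed gives $c_\epsilon\le CW$. ∎

**Proof of (G1) in Theorem A.** By Lemma 6.1, after applying similarities of $\mathbb R^3$ we have $\rho_j(0,1)\ge ca/D$. By (2.1), $\rho_j(0,1)\le CV_0^{1/3}$. So a subsequence converges in $L^1_{loc}$ to a positive superharmonic function $u\in L^6$.

Fix $x_0\in\mathbb R^3$, let $\Omega=B(x_0,1)$, and let $0<\delta<a$. By (2.1) for $u$, there is $r<1/8$ such that, for large $j$, some good ball $B(x_0,t_j)$ with $r<t_j<2r$ has perimeter less than $\delta$.

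Let $E_j$ minimize the $g_j$-perimeter among the sets between this ball and $\Omega$. Then $E_j$ is outer and $P(E_j)<a$. Since the $u_j$ are uniformly bounded below on $\Omega$, the volume $|E_j|$ is $O(\delta^{3/2})$.

Apply Lemma 2.1 to $E_j$, with radius $1/8$, at the points outside $B(x_0,1/2)$. For small $\delta$ it gives $E_j\subset B(x_0,1/2)$. So the standing assumption holds with $E=E_j$.

Proposition 5.3 now gives subconvergence in $L^6$ on a small cube centred at $x_0$. The same argument applies at $\infty$ after an inversion. Finitely many such cubes cover $S^3$, so a subsequence converges in $L^6(S^3)$. The differential inequality passes to the limit. ∎

## 7. Convergence of the metric spaces

In this section $n\ge3$, and constants may depend on $n$.

**Proposition 7.1.** *Suppose that $g_j=u_j^{4/(n-2)}g_0$ has $\mathrm{Sc}\ge0$ and $\mathrm{diam}\le D$, and that $u_j\to u\not\equiv0$ in $L^{2n/(n-2)}$. Then $g_j$ converges geometrically.*

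*Proof.* In stereographic charts we use the same letters for the conformal factors relative to $\delta$, and we take the superharmonic representative of $u$. Write $v=u^{2/(n-2)}$, $d=d_u$, $d_j=d_{g_j}$ and $\rho(x,r)=r\bar u(x,r)^{2/(n-2)}$. We need three standard facts.

- If $x_j\to x$, then $\liminf v_j(x_j)\ge v(x)$.
- On $B(x,r)$ we have $v\ge c\rho(x,r)/r$. By the weak Harnack inequality, the average of $v$ over this ball is at most $C\rho(x,r)/r\le Cv(x)$.
- If $v(x)<\infty$, the average of $|v-v(x)|$ over $B(x,r)$ tends to zero as $r\to0$.

For the last fact, lower semicontinuity and the mean value inequality give $u(x+r\,\cdot)\to u(x)$ in $L^1_{loc}$. These functions are also bounded in $L^q_{loc}$ for every $q<n/(n-2)$.

**The limit space.** Minimizing $g_j$-geodesics from $x$ to $y$ have bounded round length, so they subconverge. For each continuous $w<v$ we have $v_j\ge w$ for large $j$. Hence
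$$d\le\liminf d_j\le D.$$
The same argument with $v_j=v$ shows that $d$ is attained by curves and is lower semicontinuous in the round topology. Since $d$ also dominates a multiple of the round distance $d_0$, it is complete and geodesic.

Put $I(x,r)=\int_0^r\rho(x,t)\,dt/t$. Every curve from $x$ to $\partial B(x,r)$ has length at least $cI(x,r)$. So $I(x,r)$ is finite and tends to zero with $r$. Averaging over segments gives
$$\frac1{|B(x,r)|}\int_{B(x,r)}d(x,y)\,dy\le CI(x,r).\tag{7.1}$$
It follows that
$$\int_{B_d(x,\,CI(x,r))}v^n\ge c\rho(x,r)^n,\qquad d(x,y)\le CI(x,2|x-y|)+CI(y,2|x-y|).\tag{7.2}$$
In particular every $d$-ball has positive measure, so $(S^n,d)$ is separable.

**Convergence of distances.** The functions $d_j$ are bounded in $W^{1,1}(S^n\times S^n)$. Let $d'\ge d$ be a subsequential limit, in $L^1$ and almost everywhere.

Let $\gamma:[0,1]\to\mathbb R^n$ be a $d$-minimizing curve from $x$ to $y\ne x$, with constant Euclidean speed in some chart. Average the $g_j$-lengths of the curves $\gamma(t)+(1-t)\xi+t\zeta$ over $\xi,\zeta\in B(0,r)$. The displacement $(1-t)\xi+t\zeta$ has density at most $Cr^{-n}$, supported in $B(0,r)$.

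Let $j\to\infty$ and then $r\to0$. By the facts above and dominated convergence, the averages of $d'$ over $B(x,r)\times B(y,r)$ have upper limit at most $\int_\gamma v=d(x,y)$. So $d'=d$ almost everywhere. This proves (G2).

**The current.** On each compact set $\{v\le k\}\subset S^n$, (7.2) shows that $d$ is bi-Lipschitz to $d_0$. These sets cover almost all of $S^n$.

A $d$-Lipschitz function $\pi$ has the upper gradient $\operatorname{Lip}(\pi)v$. So $\pi\in W^{1,n}(S^n)$ and $|\nabla\pi|\le\operatorname{Lip}(\pi)v$. Apply this to the distances from a countable dense set. It shows that the metric differential [AK2] of the inclusion of $\{v\le k\}$ is at most $v(x)|\cdot|$ almost everywhere. Lower semicontinuity of $v$ gives the reverse inequality. So the approximate tangent spaces are Euclidean.

Therefore
$$\mathbf T(f,\pi_1,\dots,\pi_n)=\int_{S^n}f\,d\pi_1\wedge\dots\wedge d\pi_n$$
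is an integer rectifiable current [AK1] with mass measure $v^ndV_0$. It is a cycle, because the Jacobian of a $W^{1,n}$ map $S^n\to\mathbb R^n$ has integral zero.

**Flat convergence.** It suffices to treat a subsequence with $d_j\to d$ almost everywhere. Choose points $p_i$ independently and uniformly on $S^n$. Almost surely they are $d$-dense, $d_j(p_i,p_l)\to d(p_i,p_l)$, and $d_j(p_i,\cdot)\to d(p_i,\cdot)$ almost everywhere.

Choose $k_j\to\infty$ and positive $\delta_j\to0$ such that $|d_j-d|\le\delta_j$ on pairs from $p_1,\dots,p_{k_j}$. Attach each $(S^n,d_j)$ to $(S^n,d)$ by edges of length $\delta_j$ between the two copies of these points. Embed the resulting separable space in $\ell^\infty$. This gives isometric embeddings $\iota_j$ and $\iota$. For almost every $x$ and all $i$,
$$\limsup_j\|\iota_j(x)-\iota(x)\|\le2d(x,p_i).$$
So $\iota_j\to\iota$ almost everywhere.

Let $f,\pi_1,\dots,\pi_n$ be Lipschitz functions on $\ell^\infty$, with $f$ bounded. Then $\pi_i\circ\iota_j\rightharpoonup\pi_i\circ\iota$ in $W^{1,n}$, so the Jacobians converge as distributions. They are dominated by a multiple of $v_j^n$, which is uniformly integrable. So they converge weakly in $L^1$. Also $f\circ\iota_j\to f\circ\iota$ boundedly and almost everywhere. Hence the currents $\iota_{j\#}[\![S^n]\!]$ converge weakly to $\iota_\#\mathbf T$.

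In a Banach space, weak convergence of integral cycles of bounded mass implies flat convergence [We, Theorem 1.4]. The volumes converge by hypothesis. This proves (G3). ∎

**Proof of Theorem A.** By §6 and Proposition 7.1, it remains only to show that $\operatorname{set}\mathbf T$ is geodesic. We show that every interior point $x$ of a $d$-minimizing curve has positive lower density.

For small $r$ choose a good radius $t\in(r,2r)$. The curve passes through $x$ between two points of $\partial B(x,t)$, so their distance is at least $cI(x,r)$. On this sphere the $L^8$ mean of $v=u^2$ is at most $C\bar u(x,r)^2$. Since $8>2$, averaging over arcs on the sphere, as in Morrey's inequality, joins the two points with length at most $C\rho(x,r)$.

Thus $I(x,r)\le C\rho(x,r)$ for all small $r$. By (7.2), the lower density at $x$ is positive. ∎

**Proof of Theorem B.** By compactness of superharmonic functions, $u_j$ subconverges almost everywhere. By (1.2) and Vitali's theorem, it converges in $L^{2n/(n-2)}$ to a nonzero limit.

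Also (1.2) gives $\rho_j(x,r)\le C'r^\alpha$ locally in each chart, with $C'$ independent of $j$. By (7.2) applied to $g_j$, we get $d_j\le C'd_0^\alpha$ after enlarging $C'$. So the diameters are bounded, and Proposition 7.1 applies. The functions $d_j$ and $d$ are equicontinuous, so their convergence in $L^1$ is uniform. ∎

## 8. Proof of Theorem C

We put a definite amount of volume into a thin well, while keeping two curves along the well short. The use of such curves comes from the drawstrings of [LNN, KX]. The use of slices with a fixed area form comes from [MS].

**The well.** Let $\epsilon>0$ be small. Choose a smooth nondecreasing function $\mathfrak m$ on $[0,1]$, vanishing near $0$, such that:

- $\mathfrak m(r)\le(1-\epsilon^2)r$ on $[0,3\epsilon]$, with equality on $[\epsilon,2\epsilon]$;
- $\mathfrak m(r)\le5r/6$ on $[3\epsilon,1/4]$;
- $\mathfrak m(r)=r^3$ on $[1/4,1]$.

Solve $r'=\sqrt{1-\mathfrak m(r)/r}$ with $r(0)=0$ until $r=1$, and then continue with a round hemisphere. This gives a smooth metric $dt^2+r^2g_{S^2}$ on $S^3$ with $\mathrm{Sc}=2\mathfrak m'/r^2\ge0$. The range of $t$ is bounded independently of $\epsilon$. There is an interval $I$ of length $1$ on which $r'=\epsilon$ and $\epsilon\le r\le2\epsilon$.

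Choose a smooth function $\lambda(t)\in[0,\epsilon^{-4}]$ supported in the interior of $I$. We require that $\lambda=\epsilon^{-4}$ on the middle third of $I$, and that $|(\log(1+\lambda))'|\le C|\log\epsilon|$. In polar coordinates $(\vartheta,\phi)$ on $S^2$, set
$$N=\sqrt{1+\lambda\sin^2\vartheta},\qquad\gamma=N\,d\vartheta^2+N^{-1}\sin^2\vartheta\,d\phi^2,\qquad g_\epsilon=N^2dt^2+r^2\gamma .$$
The metric $g_\epsilon$ is smooth, because $N$ is a smooth function of $\sin^2\vartheta$ that equals $1$ at the poles.

**Scalar curvature.** With $x=\cos\vartheta$ and $f=(1-x^2)/N$, we have $\gamma=f^{-1}dx^2+f\,d\phi^2$. So $K_\gamma=-f_{xx}/2$ and $\Delta_\gamma N=(fN_x)_x$. From
$$N_x=-\lambda x/N,\qquad f_x=-x(N^{-1}+N^{-3}),\qquad fN_x=-x(1-N^{-2}),$$
we get
$$K_\gamma-\frac{\Delta_\gamma N}N=\frac3{2N}-\frac1{2N^3}+\frac{\lambda x^2(N^2-1)}{2N^5}\ge\frac1N .$$

The slices $\{t=\text{const}\}$ have principal curvatures $\frac{r'}{rN}\pm\frac{N_t}{2N^2}$, and hence $H=\frac{2r'}{rN}$. We use the standard formula
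$$\mathrm{Sc}=\frac2{r^2}\Big(K_\gamma-\frac{\Delta_\gamma N}N\Big)-\frac{2H_t}N-H^2-|\mathrm{II}|^2 .$$
On $I$ we have $r''=0$ and $|N_t/N|\le C|\log\epsilon|$. Therefore
$$r^2N^2\,\mathrm{Sc}\ge2N-2r'^2+4rr'\frac{N_t}N-\frac{r^2}2\Big(\frac{N_t}N\Big)^2\ge2-C\epsilon^2|\log\epsilon|^2>0 .$$
Outside $I$ the metric is unchanged.

**Volume and diameter.** The volume form is $r^2N\,dt\,dx\,d\phi$, and $r^2N\le C$. So the volume is bounded. Each point is within $\pi r\max N^{1/2}\le C$ of the curve $\{\vartheta=0\}$, and $N=1$ along this curve. So the diameter is bounded.

**MinA.** Before the equator of the round part we have $r'>0$, so the slices are strictly mean convex. By the maximum principle, on a closed minimal surface the function $t$ attains its maximum in the closed round hemisphere. The unit ball about such a point is round. The monotonicity formula then gives an absolute lower bound for the area. So (1.1) holds with constants independent of $\epsilon$.

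**No VF limit.** Let $W_\epsilon$ be the set where $|x|\le1/2$ and $t$ lies in the middle ninth of $I$. Its volume is at least an absolute constant $v_0>0$.

Where $|x|\le3/4$ and $t$ lies in the middle third of $I$, we have $g_\epsilon\ge c(\epsilon^{-4}dt^2+dx^2)$. So for a small absolute $\delta$, any ball of radius $2\delta$ centred in $W_\epsilon$ has $t$-extent at most $C\epsilon^2$. Its volume is therefore at most $C\epsilon^2$.

Suppose that a sequence with $\epsilon\to0$ converges in the VF sense. The limit is nonzero, since the volumes are bounded below. By [SW, Theorem 4.2], the manifolds and the limit embed isometrically in one complete separable metric space in which the currents converge weakly.

Choose finitely many open balls of radius $\delta$ that carry all but $v_0/4$ of the limit mass. Mass is lower semicontinuous on open sets, and the total masses converge. So these balls eventually carry all but $v_0/2$ of the volume of $g_\epsilon$. But together they meet $W_\epsilon$ in volume $O(\epsilon^2)$, a contradiction. ∎
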